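\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\re}{{\rm e}}
\newcommand{\ri}{{\rm i}}
\newcommand{\rd}{{\rm d}}
\newcommand{\IC}{\mathbb C}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\ID}{\mathbb D}
\newcommand{\CO}{\mathcal O}
\newcommand{\CG}{\mathcal G}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\rad}{rad}

\title{A maximum principle for the resurgent structure\\ of quantum periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

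\begin{abstract}
Gu and Mari\~no proposed that the Delabaere--Pham formula governs the Stokes discontinuities of the quantum periods of general quantum curves. We prove this for nondegenerate quantum mirror curves of any positive genus, at every smooth point of moduli space and for all Borel singularities. Each Stokes automorphism is a product of Delabaere--Pham maps with integer exponents, and these products obey the Kontsevich--Soibelman wall-crossing formula. The same holds for a large class of polynomial Hamiltonians and, in a fixed disc of the Borel plane, for arbitrary analytic quantum curves near any isolated singularities. These results follow from a maximum principle: if $\rho$ is the radius up to which the formula holds, then $-\log\rho$ is plurisubharmonic on moduli space.
\end{abstract}

\section{Introduction}

The all-orders WKB method attaches a divergent series in $\hbar$, the quantum period, to each cycle of a quantum curve. For Schr\"odinger operators, the Borel singularities of these series lie at classical periods, and their discontinuities are given by the Delabaere--Pham (DP) formula \cite{voros,ddp,dp,in}. A proof of resurgence for the WKB solutions of such operators was given in \cite{nikolaev}. This theory depends on the Stokes geometry of a second order differential equation.

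Quantum mirror curves \cite{acdkv} are difference operators of arbitrary order. Gu and Mari\~no \cite{gm} studied curves of genus one through trans-series solutions of the holomorphic anomaly equations. They conjectured formulae for the alien derivatives of the Nekrasov--Shatashvili (NS) free energy and of the Wilson loop, and showed that these imply the DP formula. They tested them numerically on the first few conifold singularities of the double well and of local $\mathbb P^2$. Their picture has been extended to the refined topological string \cite{amp}, and the algebra of alien derivatives has been related to wall-crossing \cite{dk}. Connection formulae for second order $q$-difference equations were derived in \cite{dml}. These works assume resurgence or summability, and the review \cite{gu} presents the general picture as conjectural. Explicit results are available in genus zero \cite{aht,ghn}.

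In this paper we prove the DP formula without using Stokes geometry or anomaly equations. To a point $u$ of moduli space we attach the radius $\rho(u)$ up to which the quantum periods are resurgent, with Stokes automorphisms composed of DP maps. Our main result is that \emph{$-\log\rho$ is plurisubharmonic, and extends as such across the discriminant} (Theorem \ref{psh} and Corollary \ref{maxp}). It has three consequences.
\begin{enumerate}
\item For any analytic quantum curve, $\rho$ is bounded below near a curve with arbitrary isolated singularities, such as an Argyres--Douglas point. The operator need not be a differential or difference operator (Theorem \ref{local}).
\item For polynomial Hamiltonians with a nondegenerate quasi-homogeneous leading part, $\rho=\infty$ (Corollary \ref{poly}).
\item For nondegenerate mirror curves of any positive genus, $\rho=\infty$ (Theorem \ref{mirror}).
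\end{enumerate}
In genus one, the formulae conjectured in \cite{gm} follow for the Wilson loop and for the derivative of the NS free energy, at every Borel singularity. We do not bound the Borel transforms at infinity, so Borel summability is not claimed.

Several ingredients come from earlier work. That the conifold behavior should explain the DP formula is an idea of \cite{gm}. Our analysis of a node adapts the reduction to the Weber equation of Aoki, Kawai and Takei \cite{akt}. The algebra of wall-crossing is due to Kontsevich and Soibelman \cite{ks}, who also proposed to generate it from the discriminant \cite{ks2} and related it to resurgence \cite{ks3}. Functions with jumps of this type were studied in \cite{gmn}. The maximum principle is modeled on the extension theorems of Hartogs and E.~E.~Levi (see \cite{siu}).

Section \ref{background} gives the background and defines $\rho$. Section \ref{core} proves the maximum principle. Section \ref{applications} contains the applications and returns to the examples of \cite{gm}, and section \ref{conclusions} lists open problems. The Appendix establishes an estimate at large radius.

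\section{Quantum periods and Delabaere--Pham maps}
\label{background}

\subsection{Quantum periods}

Let $f=\sum_n f_n(u)\hbar^n$ be a formal series with coefficients holomorphic in $u$. Its Borel transform is $\widehat f=\sum_n f_n\zeta^n/n!$. Its \emph{radius} $\rad f(u)$ is the supremum of the $r$ such that $|f_n|\le C\,n!\,r^{-n}$ on some neighborhood of $u$. We call $f$ \emph{Gevrey} if its radius is positive. Lower bounds on the radius are preserved by products, by derivatives in $u$, and by substitution in a holomorphic function. To see the last point, use the Banach algebra norm $\sum_n \sup|f_n|\,r^n/[M(M+1)\cdots(M+n-1)]$, in which $f-f_0$ is small for large $M$.

A family of quantum curves is a Gevrey Weyl symbol $H=\sum_n H_n(x,p;u)\hbar^n$, with $u$ in a connected complex manifold $\mathcal B$. We quantize by $p\to\hbar\partial_x$, so our $\hbar$ is $-\ri$ times that of \cite{gm}. The phase space $\mathcal X$ is either a ball in $\IC^2$, or $(\IC^*)^2$ with coordinates $\re^x,\re^p$. The classical curves $\Sigma_u=\{H_0=0\}$ will be smooth and topologically constant near the boundary of $\mathcal X$, or near infinity. They are singular over a proper analytic subset $\Delta\subset\mathcal B$, the discriminant.

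We use two standard facts.
\begin{itemize}
\item[(F1)] \emph{Preparation theorem} (\cite[Ch.~II, \S2.2]{skk}; see also \cite{akkt}). If $H_0(x_0,\cdot\,;u_0)$ has a zero of order $k$ at $p_0$, then locally $H=U\star(p^k+b_1p^{k-1}+\dots+b_k)$. Here $\star$ is the operator product, $U$ is invertible, and the $b_i(x;u;\hbar)$ are Gevrey. (A change from standard to Weyl ordering preserves this statement.)
\item[(F2)] \emph{Metaplectic covariance} (see \cite{voros77}). A linear symplectic change of $(x,p)$ acts on formal WKB solutions by a Gaussian integral, evaluated by stationary phase.
\end{itemize}
By (F1) with $k=1$, away from turning points there is a WKB solution $\psi=\exp(\hbar^{-1}\int P\,\rd x)$, and $P=P_0+\hbar P_1+\cdots$ is Gevrey. For $u\notin\Delta$, let $\Gamma=H_2(\mathcal X,\Sigma_u)$, modulo torsion, be the lattice of \emph{charges}. It carries the intersection pairing $\pair{\cdot}{\cdot}$ of the boundaries. In the ball it is just $H_1(\Sigma_u)$. The classical and quantum periods are
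\begin{equation}
Z_\gamma=\int_\gamma\rd p\wedge\rd x,\qquad
\Pi_\gamma=Z_\gamma+\oint_{\partial\gamma}\Big((P-P_0)\,\rd x+\frac\hbar2\,\rd\log\partial_pH_0\Big).
\end{equation}
The last term removes the Maslov index. By (F2), $\Pi_\gamma$ depends neither on the linear Darboux coordinates nor on how the cycle avoids turning points. Thus $\Pi$ is a Gevrey series on $\mathcal B\setminus\Delta$ with values in $\mathrm{Hom}(\Gamma,\IC)$. We call $|Z_\gamma|$ the \emph{mass} of $\gamma$.

\subsection{Sectorial functions}

Cut a small punctured disc in the $\hbar$-plane along finitely many rays $\ell$. A \emph{sectorial function} consists of a bounded holomorphic function of $(u,\hbar)$ on a slight enlargement of each sector. Near a ray it has two determinations, $f^+$ on the counterclockwise side and $f^-$ on the other. Its jump is $f^+-f^-$, and rays with no jump can be added freely. Given exponentially small holomorphic functions $j_\ell$ near the rays, we put
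\begin{equation}
\mathsf C[j]=\sum_\ell\frac1{2\pi\ri}\int_\ell\frac{j_\ell(\eta)\,\rd\eta}{\eta-\hbar},\qquad
\mathsf M[j]=\sum_{n\ge0}\hbar^n\sum_\ell\frac1{2\pi\ri}\int_\ell\frac{j_\ell(\eta)\,\rd\eta}{\eta^{n+1}},
\end{equation}
with the integrals cut off at a small value of $|\eta|$. Moving the cutoff or tilting a ray changes $\mathsf M[j]$ by a convergent series. We need the Ramis--Sibuya theorem (see \cite{loday}) with its constants.

\begin{lemma}\label{rs}
(a) $\mathsf C[j]$ is a sectorial function with jumps $j_\ell$ and asymptotic series $\mathsf M[j]$. Any sectorial function with these jumps differs from it by a function holomorphic at $\hbar=0$.

(b) If the jumps of $f$ are $O(\re^{-r/|\hbar|})$, its series has radius at least $r$. If this series vanishes, then $f=O(\re^{-r'/|\hbar|})$ for all $r'<r$.

(c) A series of radius greater than $r$ is the series of a sectorial function with jumps $O(\re^{-r/|\hbar|})$.
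\end{lemma}

\begin{proof}
Part (a) follows from the Plemelj formula and the removable singularity theorem. For (b), tilt the contours so that $|\eta-\hbar|\ge c|\eta|$. The $n$-th coefficient of $\mathsf M[j]$ is $O(n!\,r^{-n})$, and the remainder after $n$ terms is $O(n!\,r^{-n}|\hbar|^n)$. Now take $n\approx r/|\hbar|$. For (c), use $\hbar^{-1}\int_0^{r'\re^{\ri\theta}}\re^{-\zeta/\hbar}\widehat f\,\rd\zeta$, with $r<r'<\rad f$ and closely spaced angles $\theta$.
\end{proof}

\subsection{The Delabaere--Pham property}
\label{dpsec}

For $Y\in\mathrm{Hom}(\Gamma,\IC)$ we write $X_\gamma=\re^{-Y_\gamma/\hbar}$. A \emph{DP map} is
\begin{equation}
T_\gamma^\Omega:\quad Y_\beta\mapsto Y_\beta+\hbar\,\Omega\pair\gamma\beta\log(1+X_\gamma).
\end{equation}
We require $\Omega$ to be \emph{admissible}, meaning that $\Omega\pair\gamma\cdot$ is a nonzero integer-valued form. Factors $1-X_\gamma$, as in \cite{gmn}, are covered by the identity $1-X=\prod_{k\ge0}(1+X^{2^k})^{-1}$.

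Consider finite compositions of DP maps whose periods $Z_\gamma(u)$ lie in an acute sector. They act by $X_\beta\mapsto X_\beta(1+\sum_\gamma k_{\beta\gamma}X_\gamma)$, with integer coefficients. Two of them \emph{agree below mass $L$} if their coefficients coincide for $|Z_\gamma(u)|<L$. In terms of the vector fields $\xi_\gamma Y_\beta=\hbar\pair\gamma\beta X_\gamma$, we have
\begin{equation}\label{lie}
\log T_\gamma^\Omega=\Omega\sum_{k\ge1}\frac{(-1)^{k-1}}{k^2}\,\xi_{k\gamma},\qquad
[\xi_\gamma,\xi_{\gamma'}]=-\pair\gamma{\gamma'}\,\xi_{\gamma+\gamma'}.
\end{equation}
Grade the charges by the projection of $Z_\gamma(u)$ on the bisector of the sector. By (\ref{lie}), a composition with no terms of degree below $\mu$ has the form
\begin{equation}\label{leading}
Y\mapsto Y+\hbar\sum_\gamma c_\gamma\pair\gamma\cdot X_\gamma\qquad\text{modulo degree}\ge2\mu .
\end{equation}
The $c_\gamma$ that occur are admissible, because the $k_{\beta\gamma}$ are integers. We can therefore match any composition, one degree at a time, by inserting factors $T_\gamma^{c_\gamma}$ in prescribed positions. Below any given mass, it agrees with a composition in which each charge occurs once and the factors are applied in order of increasing $\arg Z_\gamma(u)$. This \emph{reordering} is the factorization of \cite{ks}.

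\begin{definition}
The series $\Pi$ is \emph{DP to order $r$} at $u_0$ if, for $u$ near $u_0$, it is the asymptotic series of a sectorial function $Y$ such that, uniformly near each ray,
\begin{equation}\label{dpdef}
Y^+=K_\ell(Y^-)+O(\re^{-r/|\hbar|}).
\end{equation}
Here $K_\ell$ is a finite composition of DP maps with $Z_\gamma(u_0)\in\ell$. We denote by $\rho(u_0)$ the supremum of these $r$.
\end{definition}

By Lemma \ref{rs}(c), $\rho\ge\rad\Pi>0$.

The data $(Y,K)$ can be \emph{transported} to any nearby point $u$. The periods $Z_\gamma(u)$ occurring in $K_\ell$ lie in a thin sector around $\ell$, on which both $Y^\pm$ are defined. Reorder $K_\ell$ at $u$, up to a large mass, as $K_k\circ\dots\circ K_1$ with one factor for each ray. Then insert $K_1(Y^-)$, $K_2K_1(Y^-),\dots$ as new determinations between $Y^-$ and $Y^+$. The result satisfies (\ref{dpdef}) at $u$. Hence $\rho$ is lower semicontinuous. The rule that the maps at $u$ are obtained by reordering those at $u_0$ is the \emph{wall-crossing formula}.

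\subsection{From jumps to the resurgent structure}

We now show that (\ref{dpdef}) has the expected meaning in the Borel plane. For alien calculus we refer to \cite{sauzin}. As in \cite{gm}, our convention for the Stokes automorphism is $s_+=s_-\mathfrak S$.

\begin{proposition}\label{borel}
Let $\mathcal E$ be a vector space of sectorial functions with common rays, and let $S_\ell\subset\ell$ be finite sets of nonzero points. Suppose that the jump on $\ell$ of each $f\in\mathcal E$ is $O(\re^{-r/|\hbar|})$ plus a finite sum of terms $\hbar^k\re^{-\omega/\hbar}\tilde f^-$, with $k\in\IZ$, $\omega\in S_\ell$ and $\tilde f\in\mathcal E$.

Then $\widehat f$ continues analytically along every path of length less than $r$ that starts at $0$ and avoids a finite set of sums of points of the $S_\ell$. Modulo exponentials with $|\omega|\ge r$, the action of $\mathfrak S_\ell-1$ on $f$ is obtained by replacing each function in the jump by its series.
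\end{proposition}

\begin{proof}
By Lemma \ref{rs}(a), $\widehat f$ is a function holomorphic in $|\zeta|<r$ plus a finite sum of integrals
\begin{equation}\label{major}
\frac1{2\pi\ri}\int_0^{\epsilon\re^{\ri\theta}}\eta^{k-1}\tilde f(\eta)\,\re^{(\zeta-\omega)/\eta}\,\rd\eta ,
\end{equation}
with $\theta=\arg\omega$. Such an integral is holomorphic in the half-plane $\mathrm{Re}\,\re^{-\ri\theta}(\zeta-\omega)<0$, in which the origin lies at depth $|\omega|$. As $\zeta$ moves along the path, we keep $\theta$ fixed until $\zeta$ is about to leave the half-plane. From then on we rotate $\theta$ so as to keep $\zeta$ inside, which is possible since $\zeta\ne\omega$.

A rotation adds an entire function, and also the integral of the jump of $\tilde f$ whenever $\theta$ crosses a ray $\ell$. The error term of this jump gives a function holomorphic for $\mathrm{Re}\,\re^{-\ri\theta}(\zeta-\omega)<r$, hence along the rest of the path. The other terms are integrals (\ref{major}) with $\omega$ replaced by $\omega+\omega'$, $\omega'\in S_\ell$. The point $\zeta$ lies at depth greater than $|\omega'|$ in their half-planes, and we treat them in the same way. The path advances by a definite length between successive generations of integrals, so the number of generations is bounded. This proves the continuation.

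To find $\mathfrak S_\ell$, take $\ell=\IR_+$ and let the path follow $\ell$, passing just above the singular points. For integrals with $\mathrm{Im}\,\omega<0$, rotate $\theta$ directly to $-\pi/2$. All the integrals so generated again have $\mathrm{Im}\,\omega<0$, and they end up holomorphic near the real axis. The case $\mathrm{Im}\,\omega>0$ is symmetric, and the ray $\IR_-$ needs no rotation. For $\omega\in\ell$ we rotate clockwise, starting from $\tilde f^-$. This generates only integrals with $\mathrm{Im}\,\omega<0$. The singularity at $\omega\in\ell$ is therefore that of the original integrals (\ref{major}) with this $\omega$. Each is the standard representative of the singularity attached to $\hbar^k\re^{-\omega/\hbar}\tilde f$, namely a polar part plus a logarithm times a Borel transform. By definition, these singularities are the components of $\mathfrak S_\ell-1$.
\end{proof}

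Apply this to the span of the functions $Y_\beta$ and $\re^{(Z_\gamma-Y_\gamma)/\hbar}$. We find that $\widehat\Pi$ continues along paths of length less than $\rho$, with singularities only at classical periods. Below mass $\rho$ we have
\begin{equation}\label{stokes}
\mathfrak S_\ell\Pi=K_\ell(\Pi),\qquad
\dot\Delta_\omega\Pi_\beta=\hbar\sum_{Z_\gamma=\omega}\mathsf S_\gamma\pair\gamma\beta\,\re^{-\Pi_\gamma/\hbar},
\end{equation}
where the rational Stokes constants are defined by $\log K_\ell=\sum_\gamma\mathsf S_\gamma\xi_\gamma$. If $\rho=\infty$, then $\widehat\Pi$ is endlessly continuable and (\ref{stokes}) holds at every singularity.

\section{A maximum principle}
\label{core}

In this section we assume that the periods are nondegenerate:
\begin{equation}\label{N}
\text{no nonzero $\gamma\in\Gamma\otimes\IR$ has $Z_\gamma\equiv0$ as a function of $u$.}
\end{equation}
In the applications this is arranged by enlarging the family. Until section \ref{nodes}, the only other property of $\Pi$ that we use is that it is Gevrey.

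\subsection{The first deviation from the Delabaere--Pham formula}

The DP property is nonlinear, but the obstruction to increasing $r$ by a small amount is linear. Let $Y$ be a sectorial function with series $\Pi$. For $\pair\gamma\cdot\ne0$ and $Z_\gamma\neq0$ we define
\begin{equation}
g_\gamma=\mathsf M\big[\hbar\pair\gamma\cdot X_\gamma(Y)\big],
\end{equation}
with a single jump on the ray through $Z_\gamma$. Since $X_\gamma=\re^{-Z_\gamma/\hbar}(\re^{-\Pi_{\gamma,1}}+O(\hbar))$, the coefficients satisfy, locally uniformly in $u$,
\begin{equation}\label{large}
g_{\gamma,n}=\frac{\pair\gamma\cdot}{2\pi\ri}\,(n-2)!\,Z_\gamma^{1-n}\big(\re^{-\Pi_{\gamma,1}}+o(1)\big).
\end{equation}
By (\ref{N}), finitely many $Z_\gamma$ are distinct at a generic point, and there the leading exponentials cannot cancel. So for finite sums with constant coefficients,
\begin{equation}\label{indep}
\rad\Big(\sum c_\gamma g_\gamma\Big)(u)=\min\{|Z_\gamma(u)|:\ c_\gamma\ne0\}.
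\end{equation}

From now on we reorder the maps in (\ref{dpdef}) so that each charge occurs once. The lightest charges then contribute $\sum\Omega\, g_\gamma$ to $\Pi$, and their contributions cannot cancel. By (\ref{indep}), \emph{every charge in (\ref{dpdef}) has mass at least $\min(r,\rad\Pi)$}.

Fix $u_0$ with $\rho(u_0)<\infty$. Put $4m=\rad\Pi(u_0)$, and choose $r$ with
\begin{equation}
\rho(u_0)-m<r<\rho(u_0).
\end{equation}
Let $(Y,K)$ satisfy (\ref{dpdef}) at $u_0$. Both $r$ and the masses of the charges exceed $3m$. We work in a small neighborhood $\mathcal U$ of $u_0$, on which $\rad\Pi>3m$ and the $X_\gamma$ occurring in $K_\ell$ are $O(\re^{-2m/|\hbar|})$ near $\ell$. We define the \emph{defect}
\begin{equation}
D=\Pi-\mathsf M[j],\qquad j_\ell=K_\ell(Y^-)-Y^- .
\end{equation}
By Lemma \ref{rs}, $\rad D\ge r$ on $\mathcal U$.

\begin{lemma}\label{step}
Let $u\in\mathcal U$ and $r<s<r+2m$. Then $\rho(u)>s$ if and only if there are finitely many admissible constants $c_\gamma$ such that
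\begin{equation}\label{linear}
\rad\Big(D-\sum c_\gamma g_\gamma\Big)(u)>s .
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{indep}), the charges in (\ref{linear}) have mass at least $r$. Changing the determination of $Y$ then changes $g_\gamma$ by a series of radius at least $r+2m$, which does not affect (\ref{linear}). Transporting $(Y,K)$ to $u$ is harmless for the same reason, and because the new $j$'s add up to the old ones up to an arbitrarily high mass. We therefore assume that this has been done. We write $\CO_a$ for a quantity that is $O(\re^{-a'/|\hbar|})$ for every $a'<a$, on neighborhoods of $u$ and of the rays that may depend on $a'$. Both $K_\ell-\mathrm{id}$ and its derivative in $Y$ are $\CO_{2m}$.

Assume (\ref{linear}). Add the terms $\hbar c_\gamma\pair\gamma\cdot X_\gamma(Y^-)$ to $j$, each on its own ray, and call the result $j'$. The series $\Pi-\mathsf M[j']$ has radius greater than some $s'>s$. By Lemma \ref{rs}(a) and (c), there is a sectorial function $Y'$ with series $\Pi$ and jumps $j'+\CO_{s'}$. By Lemma \ref{rs}(b), $Y'-Y=\CO_r$. Let $K'_\ell$ be $K_\ell$ followed by the maps $T_\gamma^{c_\gamma}$ on $\ell$. Then
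\[
K'_\ell(Y'^-)-Y'^-=j'_\ell+\CO_{r+2m},
\]
and so $\rho(u)\ge\min(s',r+2m)>s$.

Conversely, let $(Y',K')$ satisfy (\ref{dpdef}) at $u$ to order $s'>s$, and put $j'_\ell=K'_\ell(Y'^-)-Y'^-$. The charges of $K'$ also have mass above $2m$. Let $\mu$ be the lowest mass at which $K$ and $K'$ differ on some ray, and let $t=\min(\mu,r)$. If $Y'-Y=\CO_a$, then its jumps are $\CO_{\min(a+2m,t)}$. Starting from $a=0$ and applying Lemma \ref{rs}(b) repeatedly, we obtain $Y'-Y=\CO_t$. Applying (\ref{leading}) to $K'_\ell\circ K_\ell^{-1}$ gives
\[
j'_\ell-j_\ell=\hbar\sum c_\gamma\pair\gamma\cdot X_\gamma(Y^-)+\CO_{t+2m},
\]
with admissible $c_\gamma$, the lightest of which has mass $\mu$. Since $\Pi-\mathsf M[j']$ has radius at least $s'$, the series $D-\sum c_\gamma g_\gamma$ has radius at least $\min(s',t+2m)$. If $\mu<r$, this contradicts (\ref{indep}) and $\rad D\ge r$. Hence $t=r$, and (\ref{linear}) follows.
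\end{proof}

The proof that $\mu\ge r$ only requires both sets of data to hold to order $r$. Thus, under (\ref{N}), the maps $K_\ell$ are \emph{unique} below mass $\rho$. By section \ref{dpsec} they obey the wall-crossing formula.

\subsection{Plurisubharmonicity}

We count the constant $-\infty$ as a plurisubharmonic function.

\begin{theorem}\label{psh}
If $\Pi$ is Gevrey and (\ref{N}) holds, then $v=-\log\rho$ is plurisubharmonic on $\mathcal B\setminus\Delta$.
\end{theorem}

\begin{proof}
\emph{Reduction to one variable.} We know that $v$ is upper semicontinuous. Any small linear disc is a uniform limit of embedded discs, with the same center, on which (\ref{N}) still holds. To construct them, choose $\mathrm{rank}\,\Gamma$ generic points close to distinct noncentral points of the disc. Evaluation of $Z$ at these points is injective on $\Gamma\otimes\IR$, and Lagrange interpolation bends the disc through them. By Fatou's lemma, it suffices to prove that $v$ is subharmonic on such discs. We use local coordinates $u=(\tau,w)$ in which the disc is the slice $w=0$.

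Suppose that $v$ is not subharmonic there. Then on some subdisc it exceeds a harmonic function that dominates it on the boundary. After adding $\epsilon|\tau|^2$, with $\epsilon>0$ small, the difference still has an interior maximum. We take this point as the origin $u_0$. We obtain a harmonic function $h_0$ such that, near the origin,
\begin{equation}\label{touch}
\rho(\tau,0)\ge R(\tau):=\re^{h_0(\tau)+\epsilon|\tau|^2},\qquad\rho(u_0)=R(0).
\end{equation}
We apply Lemma \ref{step} around $u_0$, shrinking $\mathcal U$ so that $r<R<r+2m$.

\emph{Only finitely many charges matter.} At each point of the slice, (\ref{linear}) can be satisfied for every $s\in(r,R(\tau))$. By (\ref{indep}), this defines $c_\gamma(\tau)$ uniquely on the open set $O_\gamma=\{|Z_\gamma|<R\}$, where absent charges have $c_\gamma=0$. Since (\ref{linear}) is an open condition, $c_\gamma$ is locally constant on $O_\gamma$. It vanishes where $|Z_\gamma|<r$.

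Fix concentric discs $\ID_1\Subset\ID_2$, relatively compact in the slice. Suppose that $c_\gamma\ne0$ at a point of $O_\gamma\cap\ID_1$. On the component of $O_\gamma\cap\ID_2$ containing that point we have $|Z_\gamma|\ge r$. The function $\log(R/|Z_\gamma|)$ is therefore positive and subharmonic on it, and vanishes on the part of its boundary inside $\ID_2$. So the component reaches $\partial\ID_2$. In particular, every concentric circle between $\ID_1$ and $\ID_2$ contains a point with $|Z_\gamma|\le r+2m$.

If this happened for infinitely many $\gamma$, a subsequence of $\gamma/\|\gamma\|$ would converge to a nonzero element of $\Gamma\otimes\IR$ whose period has a zero on each of these circles. That period would vanish on the slice, contrary to (\ref{N}). So only finitely many charges $\gamma_1,\dots,\gamma_k$ occur. We write $Z_i,g_i$ for $Z_{\gamma_i},g_{\gamma_i}$. A charge with $Z_i(u_0)=0$ does not occur near the origin, and we discard it.

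\emph{A harmonic test function.} Let $\ID=\{|\tau|<\delta\}$ be so small that the $Z_i$ have no zeros, and the $g_i$ are defined, near its closure. Put $h=h_0+\sigma$, where $0<\sigma<\epsilon\delta^2$ is chosen so that $\re^{h(0)}\ne|Z_i(u_0)|$ for all $i$. Then
\[
\re^h<R\ \text{ on }\partial\ID,\qquad \re^{h(0)}>\rho(u_0).
\]
Each point of $\partial\ID\times\{0\}$ thus has a neighborhood in $\mathcal B$ on which
\begin{equation}\label{bdry}
D_n-\sum_ic_i\,g_{i,n}=O\big((n-2)!\,\re^{-nh}\big).
\end{equation}
The constants $c_i$ are admissible or zero, and they may depend on the neighborhood. We claim that an estimate of the same form holds near $u_0$. Lemma \ref{step} with $s=\rho(u_0)$ then gives $\rho(u_0)>\rho(u_0)$, and this contradiction proves the theorem.

\emph{Extension to the center.} If $k=0$, the claim is the ordinary maximum principle. Otherwise, choose $\beta\in\Gamma$ with $\pair{\gamma_i}\beta\ne0$ for all $i$. Let $d_n$ and $e_{i,n}$ be the $\beta$-components of $D_n$ and $g_{i,n}$, divided by $(n-2)!$. By (\ref{large}), $e_{i,n}=Z_i^{-n}(a_i+o(1))$, where $a_i$ has no zeros. Define meromorphic functions $c_{i,n}(u)$ by
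\begin{equation}\label{cramer}
d_{n+l}=\sum_{i}c_{i,n}\,e_{i,n+l},\qquad l=0,\dots,k-1 .
\end{equation}
The determinant $V_n=\det(Z_i^ne_{i,n+l})$ converges uniformly to $V=\det(a_iZ_i^{-l})$. This is a nonvanishing multiple of a Vandermonde determinant, so by (\ref{N}) it is not identically zero on the slice.

By Cramer's rule, $V_nc_{i,n}$ is holomorphic. Where (\ref{bdry}) holds, we have
\begin{equation}\label{cb}
V_nZ_i^{-n}(c_{i,n}-c_i)=O(\re^{-nh}).
\end{equation}
The unknown constants drop out of the holomorphic function $V_nV_{n+1}Z_i^{-n}(c_{i,n+1}-c_{i,n})$. It is therefore $O(\re^{-nh})$ on all of $\partial\ID$, uniformly for small $w$. Since $h$ is harmonic, the same bound holds inside $\ID$. Hence
\begin{equation}\label{incr}
c_{i,n+1}-c_{i,n}=O\big(|Z_i|^n\re^{-nh}\big),\qquad\text{locally uniformly on }\{V\ne0\}.
\end{equation}

If $|Z_i(u_0)|>\re^{h(0)}$, put $c_i^*=0$. If $|Z_i(u_0)|<\re^{h(0)}$, consider the component of $\{|Z_i|<\re^h\}$ that contains $u_0$. It remains connected when $\{V=0\}$ is removed, and by (\ref{incr}) the $c_{i,n}$ converge there to a holomorphic function. Since $\log|Z_i|-h$ is harmonic, the component reaches a point of $\partial\ID\times\{0\}$ at which $|Z_i|<\re^h$. Near that point, (\ref{cb}) shows that the limit is the constant $c_i$. The limit is therefore this constant throughout, and we call it $c_i^*$. It does not depend on $\beta$.

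In both cases, summing (\ref{incr}) gives $c_{i,n}-c_i^*=O(|Z_i|^n\re^{-nh})$ on a small circle around $\tau=0$ that avoids the zeros of $V$, uniformly for small $w$. By (\ref{cramer}),
\[
d_n-\sum_ic_i^*e_{i,n}=O(\re^{-nh})
\]
on this circle, and hence inside it. The allowed $\beta$ span $\Gamma\otimes\IR$, so the claim follows.
\end{proof}

\subsection{Conifold points}
\label{nodes}

As $u$ approaches the discriminant, $\rad\Pi$ tends to zero in general. We now show that $\rho$ does not.

\begin{proposition}\label{conifold}
Suppose that the singularities of $\Sigma_{u_*}$ are nodes, with vanishing cycles $\delta_i$. There is an $r>0$ such that $\Pi$ is DP to order $r$ at all $u\notin\Delta$ near $u_*$. The only DP maps needed are the $T^1_{\pm\delta_i}$.
\end{proposition}

\begin{proof}
Choose generic linear Darboux coordinates, so that $\partial_p^2H_0\ne0$ at the nodes. By (F1) with $k=2$, followed by conjugation with $\exp(\int b_1\rd x/2\hbar)$, the equation near a node becomes $\hbar^2\psi''=Q\psi$. At $u_*$ the function $Q_0$ has a double zero, and a change of variable makes it $x^2/4$. The equation is transformed into the Weber equation $\hbar^2\Psi''=(z^2/4-a)\Psi$ by formal series $z(x;u;\hbar)$ and $a(u;\hbar)$ satisfying
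\begin{equation}\label{weber}
Q=z'^2\Big(\frac{z^2}4-a\Big)-\frac{\hbar^2}2\{z;x\},
\end{equation}
where $\{z;x\}$ is the Schwarzian derivative \cite{akt}.

We need the coefficients of $z$ and $a$ to be holomorphic on a fixed neighborhood of $u_*$. At $z=x$, $a=0$, the linearization of the first term on the right of (\ref{weber}) sends the variation $x^k$ of $z$ to $(k+1)x^{k+1}/2$, and the variation $1$ of $a$ to $-1$. It is an isomorphism between the Banach spaces with norms $|a|+\sum(k+1)|z_k|\epsilon^k$ and $\sum|Q_k|\epsilon^k$ on Taylor coefficients. The implicit function theorem solves (\ref{weber}) at order $\hbar^0$. For $u$ near $u_*$, the linearization stays invertible for all radii in $[\epsilon/2,\epsilon]$. The higher orders are then solved successively, on a decreasing sequence of radii in this interval.

Apart from the Maslov term, only the part of $P\,\rd x$ that is odd under exchange of the two sheets contributes a singular term. This part is invariant under (\ref{weber}). For the Weber equation, its integral around the vanishing cycle is $2\pi\ri a$. Its integral across the neck, between the two points over a fixed $z\neq0$, is
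\begin{equation}
a\log a+\hbar\,\varphi(a/\hbar),\qquad\varphi(y)=\sum_{n\ge1}\frac{(2^{1-2n}-1)B_{2n}}{2n(2n-1)}\,y^{1-2n},
\end{equation}
up to a series with coefficients holomorphic at $a=0$. This is the known Voros coefficient of the Weber equation \cite{voros,takei}. Every cycle is a sum of such crossings and of arcs that stay away from nodes and turning points. Therefore
\begin{equation}\label{nodal}
\Pi_\gamma=E_\gamma+\sum_i\pair{\delta_i}\gamma\big(a_i\log a_i+\hbar\,\varphi(a_i/\hbar)\big),\qquad a_i=\frac{\Pi_{\delta_i}}{2\pi\ri},
\end{equation}
where the coefficients of $E_\gamma$ and $a_i$ are holomorphic on a fixed neighborhood of $u_*$. The classical limit of (\ref{nodal}) is the Picard--Lefschetz formula, and it fixes our sign convention for the pairing.

By (\ref{nodal}), $E_\gamma$ and $a_i$ are Gevrey away from $\Delta$. Take a small disc through $u_*$ whose boundary avoids $\Delta$. The maximum principle on this disc and on its small translates shows that both series have radius greater than some $r>0$ near $u_*$.

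Now fix $u\notin\Delta$ near $u_*$. In (\ref{nodal}), replace $E_\gamma$ and $a_i$ by the sectorial functions of Lemma \ref{rs}(c). The series $\varphi$ is the Stirling expansion of
\[
\varphi_R(y)=\log\Gamma(\tfrac12+y)-y\log y+y-\tfrac12\log2\pi
\]
away from the negative axis, and of $\varphi_L(y)=-\varphi_R(-y)$ away from the positive axis. We replace $\varphi$ by $\varphi_R$ where $\mathrm{Re}(Z_{\delta_i}(u)/2\pi\ri\hbar)>0$, and by $\varphi_L$ on the other side. The reflection formula gives
\[
\varphi_L(y)-\varphi_R(y)=\log(1+\re^{\mp2\pi\ri y})\qquad\text{for }\pm\mathrm{Im}\,y<0 .
\]
So the jumps on the rays through $\pm Z_{\delta_i}$ are given by $T^1_{\pm\delta_i}$, and all other contributions to the jumps are $O(\re^{-r/|\hbar|})$.
\end{proof}

\begin{corollary}\label{maxp}
Assume (\ref{N}), and assume that the curves have at most nodes outside an analytic subset of $\mathcal B$ of codimension at least two. Then $-\log\rho$ extends to a plurisubharmonic function on all of $\mathcal B$.
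\end{corollary}

\begin{proof}
A plurisubharmonic function extends across an analytic set near which it is locally bounded above. It always extends across an analytic set of codimension at least two \cite{gr}. The result now follows from Theorem \ref{psh} and Proposition \ref{conifold}.
\end{proof}

\section{Applications and examples}
\label{applications}

\subsection{Analytic curves and polynomial Hamiltonians}

\begin{theorem}\label{local}
Let $H$ be any family of Gevrey symbols defined near a closed ball in $\IC^2$. Suppose that, along the boundary sphere, $\Sigma_{u_*}$ satisfies $\rd H_0\ne0$ and is transverse to the sphere. Its singularities inside the ball are arbitrary. Then there is an $r>0$ such that $\Pi$ is DP to order $r$ at every $u$ near $u_*$ for which $\Sigma_u$ is smooth.
\end{theorem}

\begin{proof}
Add to $H_0$ a general polynomial of degree $n\ge2$, with small coefficients as new parameters. The 2-jet of $H_0$ at any point can now be varied freely. A singular point that is not a node imposes four conditions on the point and the parameters, so the corresponding curves have codimension at least two.

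The derivative of $Z_\gamma$ along a polynomial $\phi$ is $-\oint\phi\,\rd x/\partial_pH_0$. On a smooth fiber, which is an open Riemann surface, every cohomology class is represented by a holomorphic form. Every holomorphic function on the fiber extends to the ball, and is thus a limit of polynomials. So for large $n$ these forms span $H^1$ of one smooth fiber, and (\ref{N}) follows by analytic continuation.

By Corollary \ref{maxp}, $-\log\rho$ is bounded above near $u_*$. Finally, we restrict (\ref{dpdef}) to the original family.
\end{proof}

\begin{corollary}\label{poly}
Let $H(x,p;\hbar)$ be a polynomial. Give $x,p,\hbar$ positive integer weights $a,b,a+b$. Suppose that all terms have weight at most $d$, and that the part of $H_0$ of weight $d$ has an isolated critical point. If $\{H_0=0\}$ is smooth, its quantum periods have $\rho=\infty$.
\end{corollary}

\begin{proof}
The symbol $H^\lambda=\lambda^dH(\lambda^{-a}x,\lambda^{-b}p;\lambda^{-a-b}\hbar)$ is polynomial in $\lambda$. At $\lambda=0$ its curve is a quasi-homogeneous cone, transverse to the unit sphere, so Theorem \ref{local} applies. For small $\lambda>0$ the unit ball contains all the homology of the curve, and $\Pi^\lambda(\hbar)=\lambda^{a+b}\Pi(\lambda^{-a-b}\hbar)$. Hence $\rho\ge r\lambda^{-a-b}$, with $r$ independent of $\lambda$. Now let $\lambda\to0$.
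\end{proof}

\subsection{Quantum mirror curves}

Let $N$ be a convex lattice polygon with at least one interior lattice point. Consider the Weyl symbol
\begin{equation}\label{mc}
H=\sum_{\alpha\in N\cap\IZ^2}u_\alpha\,\re^{\alpha_1x+\alpha_2p}.
\end{equation}
Let $\mathcal B$ be the set of coefficients that are \emph{nondegenerate} at infinity: the coefficients at the corners are nonzero, and the polynomial attached to each side has simple roots.

\begin{theorem}\label{mirror}
For every $u\in\mathcal B$ with $\Sigma_u$ smooth, $\rho(u)=\infty$. Thus the Borel transforms of the quantum periods of (\ref{mc}) are endlessly continuable, with singularities only at classical periods. All their Stokes automorphisms have the form (\ref{stokes}), and they obey the wall-crossing formula.
\end{theorem}

\begin{proof}
We first check (\ref{N}). The derivatives of $Z_\gamma$ are, up to sign, the periods of the forms $\re^{\alpha_1x+\alpha_2p}\rd x/\partial_pH$. By adjunction on the toric surface of $N$, these span the differentials on the compactified curve with at most simple poles at the punctures. Let $\gamma$ be real, with $Z_\gamma\equiv0$. The holomorphic differentials show that $\partial\gamma$ is a combination of loops around punctures, and the other differentials show that $\partial\gamma=0$. So $\gamma$ is a multiple of the compact torus in $(\IC^*)^2$. This has period $\pm4\pi^2$, and hence $\gamma=0$.

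Next, the pairs consisting of a point of $\mathcal X$ and a curve singular at that point form an irreducible variety of dimension $\dim\mathcal B-1$. The Hessian is not everywhere degenerate on it. Indeed, divide the sum of the corner monomials by an interior monomial. The result has a nondegenerate minimum on $\IR^2$, and its level set there has a node. So curves with worse singularities have codimension at least two, and Corollary \ref{maxp} applies.

In the Appendix we construct positive integers $\nu(\alpha)$, for the interior points $\alpha$, with the following property. Put $u_\alpha(\tau)=u_\alpha+\tau^{\nu(\alpha)}$ at interior points, and keep the other coefficients fixed. Then
\begin{equation}\label{lr}
\rad\Pi(u(\tau))\to\infty\qquad\text{as }\tau\to\infty .
\end{equation}
Since $\rho\ge\rad\Pi$, the extension of $-\log\rho$ pulls back to a subharmonic function of $\tau\in\IC$ that tends to $-\infty$. It is therefore identically $-\infty$. In particular, $\rho(u(0))=\infty$.
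\end{proof}

The same argument shows that the Stokes constants are fixed by the classical geometry. Suppose that another collection of maps $\widetilde K_\ell(u)$ has the following three properties:
\begin{itemize}
\item it obeys the wall-crossing formula;
\item it agrees with Proposition \ref{conifold} below a fixed mass near each nodal curve;
\item its lightest mass tends to infinity along each $u(\tau)$.
\end{itemize}
Let $\mu(u)$ be the lowest mass at which it differs from $K_\ell(u)$. By wall-crossing, $\mu$ is lower semicontinuous. A lightest discrepancy at $u_0$, of charge $\gamma$, survives reordering, so $\mu\le|Z_\gamma|$ near $u_0$, with equality at $u_0$. Hence $-\log\mu$ is plurisubharmonic. It extends to $\mathcal B$ and tends to $-\infty$ along $u(\tau)$, so $\widetilde K=K$.

\subsection{Free energy and Wilson loops}

We now specialize to the setting of \cite{gm}. The curve has genus one and a single modulus $u$. The quantum periods of charges in the kernel of the pairing, which are the mass parameters, do not depend on $u$. A frame is a pair $A,B\in\Gamma\otimes\mathbb Q$ with $\pair AB=1$ and $\partial_uZ_A\ne0$. Let $\mathsf u(t;\hbar)$ solve $\Pi_A(\mathsf u;\hbar)=t$, and put $\CG_\gamma=\Pi_\gamma(\mathsf u;\hbar)$. Up to normalization, the Wilson loop is $\mathcal W=\log\mathsf u$, where $u\ne0$, and the NS free energy is defined by $\hbar\,\partial_t\mathcal F=\CG_B$.

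\begin{corollary}
The Borel transforms of $\mathcal W$ and $\partial_t\mathcal F$ continue in the same way as $\widehat\Pi$. For $|\omega|<\rho$, and in every frame,
\begin{equation}\label{ns}
\dot\Delta_\omega\partial_t\mathcal F=-\hbar\sum_{Z_\gamma=\omega}\mathsf S_\gamma\,\partial_t\re^{-\CG_\gamma/\hbar},\qquad
\dot\Delta_\omega\mathcal W=-\hbar\sum_{Z_\gamma=\omega}\mathsf S_\gamma\pair\gamma A\,\re^{-\CG_\gamma/\hbar}\,\partial_t\mathcal W .
\end{equation}
\end{corollary}

\begin{proof}
Solve $Y_A(\mathsf u;\hbar)=t$ on each sector, and put $\CG=Y(\mathsf u;\hbar)$. Near a ray, define $t'$ by $\mathsf u^+(t)=\mathsf u^-(t')$. Up to $O(\re^{-r/|\hbar|})$, (\ref{dpdef}) gives
\begin{equation}\label{implicit}
K_\ell\big(\CG^-(t')\big)_A=t,\qquad\CG^+(t)=K_\ell\big(\CG^-(t')\big).
\end{equation}
Since $t'-t$ is exponentially small, finitely many iterations and Taylor's formula solve these equations to any order less than $r$. Proposition \ref{borel} therefore applies to the algebra generated by $\mathcal W$, the $\CG_\beta$, the $\exp[(\CG_\gamma|_{\hbar=0}-\CG_\gamma)/\hbar]$, and their $t$-derivatives.

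Equations (\ref{implicit}) apply $K_\ell$ to a parametrized curve and then reparametrize it by its $A$-component. This is a group action, so $\log\mathfrak S_\ell$ is the infinitesimal action of $\log K_\ell$. For the generator $\xi_\gamma$ we have $t'-t=-\hbar\pair\gamma AX_\gamma$, which gives the second formula in (\ref{ns}). The variation of $\CG_B$ is
\[
\hbar\big(\pair\gamma B-\pair\gamma A\,\partial_t\CG_B\big)X_\gamma=\hbar\,(\partial_t\CG_\gamma)X_\gamma ,
\]
because $\gamma-\pair\gamma BA+\pair\gamma AB$ lies in the kernel of the pairing. This gives the first formula.
\end{proof}

Up to normalization, (\ref{ns}) are the formulae conjectured in \cite{gm}. They include the equality of the two Stokes constants, their independence of the frame, and the vanishing of $\dot\Delta_\omega\mathcal W$ when $\omega$ is an $A$-period. We state the first for $\partial_t\mathcal F$ because the periods determine $\mathcal F$ only up to a series independent of $t$. If the charges on a ray are multiples of a primitive $\gamma$, then (\ref{lie}) gives
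\begin{equation}
\mathsf S_{n\gamma}=\sum_{k|n}\frac{(-1)^{k-1}}{k^2}\,\Omega(n\gamma/k).
\end{equation}
The further assumption in \cite{gm}, that the normalized Stokes constants do not depend on $n$, holds exactly when only $\Omega(\gamma)$ is nonzero.

\begin{example}
\emph{The double well.} Corollary \ref{poly} applies, with weights $(a,b)=(1,2)$. The curve has two nodes at the bottom of the wells and one at the top of the barrier. By Proposition \ref{conifold}, the total Stokes constants of the two towers near these points are $2(-1)^{n-1}/n^2$ and $(-1)^{n-1}/n^2$. Their ratio agrees with the numerical values $\ri\hbar^2/\pi$ and $\ri\hbar^2/2\pi$ of \cite{gm}.
\end{example}

\begin{example}
\emph{Local $\mathbb P^2$.} Theorem \ref{mirror} applies to $\re^x+\re^p+\re^{-x-p}+u$ whenever $u^3\ne-27$, including the orbifold point $u=0$. Near a conifold point, $\mathsf S_{n\delta}=(-1)^{n-1}/n^2$ for all $n$ with $|nZ_\delta|$ below a fixed radius. This was tested in \cite{gm} for $n\le3$. The formulae (\ref{stokes}) and (\ref{ns}) also hold for the towers of complex singularities detected there, whose discontinuities were not computed.
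\end{example}

\section{Conclusions and outlook}
\label{conclusions}

We have shown that the radius of validity of the DP formula obeys a maximum principle. For mirror curves, the formula then follows everywhere in moduli space from two local inputs: the reflection formula for the Gamma function at a node, and the growth of the Borel radius near large radius.

Some questions remain open. Our estimates are not uniform in the order $r$, and Borel summability would require control of that dependence. We have characterized the Stokes constants by wall-crossing and boundary conditions. To identify them with Donaldson--Thomas invariants, one would have to verify the same conditions for those invariants, which we have not done. Finally, Theorem \ref{psh} makes no reference to a curve. It may therefore be useful for integrable systems with several degrees of freedom, given an analogue of Proposition \ref{conifold}.

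\appendix

\section{The estimate at large radius}

Here we prove (\ref{lr}). We fix a large number $L$ and let $\tau\to\infty$. All the bounds below are uniform in $\arg\tau$, and they hold on a small neighborhood of $u(\tau)$ in $\mathcal B$.

\paragraph{The weights.}
Take a small positive power of the product of the distances to the lines bounding $N$. This function is strictly concave inside $N$ and vanishes on the boundary. Perturb its values at the interior lattice points to generic rationals, and clear denominators. This defines $\nu$.

The upper convex hull of the graph of $\nu$ induces a triangulation, whose vertices are the corners of $N$ and all its interior lattice points. No inner edge joins two corners, because the hull is positive inside $N$. By Pick's formula, each triangle is either unimodular, or has a side of $N$ as its base and lattice height one.

\paragraph{The cycles.}
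For large $\tau$ the curve is smooth. It is glued from one piece for each triangle, along long cylinders dual to the inner edges (Viro's construction; see \cite[Ch.~11]{gkz} and \cite{mikhalkin}). An $SL(2,\IZ)$ transformation that makes the base of the triangle horizontal, followed by a translation of $(x,p)$, gives a chart in which the piece converges to
\[
\re^p=F(\re^x).
\]
Here $F$ is a polynomial with simple nonzero roots. The two other sides of the triangle correspond to the ends $\mathrm{Re}\,x\to\pm\infty$. On the piece, and up to distance $L$ past the middle of the adjacent cylinders, the monomials outside the triangle are suppressed by a power of $|\tau|$.

Any side of a unimodular triangle can serve as its base. Hence $H_1(\Sigma)$ is generated by cycles of two kinds. The first are loops around a cylinder or a puncture, each lying in one chart. The second are chains of arcs, each of which runs in one chart from the middle of a cylinder to the middle of the next. We keep all of them at a fixed distance from the zeros of $F(\re^x)$.

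\paragraph{The solution along an arc.}
After multiplication by a monomial operator, the equation reads $\sum_ja_j(x,\hbar)\psi(x+j\hbar)=0$. The base lies in row $j=0$ and the apex in row $j=1$. Write
\[
\frac{\psi(x+\hbar)}{\psi(x)}=\re^q,\qquad q=\log(-a_0/a_1)+f .
\]
Let $S_jf=\sum_{i=0}^{j-1}f(x+i\hbar)$ for $j>0$, and $S_jf=-\sum_{i=j}^{-1}f(x+i\hbar)$ for $j<0$. Then
\begin{equation}\label{fix}
f=\log\Big(1+\sum_{j\ne0,1}\epsilon_j\,\re^{S_jf}\Big),\qquad\epsilon_j=\frac{a_j}{a_0}\,\re^{S_j\log(-a_0/a_1)} .
\end{equation}
Let $x$ range over a fixed-width neighborhood of the arc, together with the discs of radius $L+1$ around its ends. Let $\hbar$ range over a small fixed disc. On this set the $\epsilon_j$ are holomorphic and bounded by some $\epsilon$, which tends to zero as $\tau\to\infty$.

Solve (\ref{fix}) as $f=\sum_{k\ge1}f^{(k)}$, where $f^{(k)}$ is homogeneous of degree $k$ in the $\epsilon_j$. Put $J=\max|j|$. The term $f^{(k)}$ involves shifts by at most $Jk|\hbar|$. On a slightly smaller set of $x$, it is therefore holomorphic for $|\hbar|\le c/k$, with $c$ fixed. The majorant equation $y=-\log(1-2J\epsilon\,\re^{Jy})$ bounds it there by $(C\epsilon)^k$. Put $C\epsilon=\re^{-2\Lambda}$. By Cauchy's inequality and $k^n\le n!\,\Lambda^{-n}\re^{\Lambda k}$, the coefficient of $\hbar^n$ in $f$ is at most
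\[
\sum_{k\ge1}\re^{-2\Lambda k}(k/c)^n\le n!\,(c\Lambda)^{-n}\sum_{k\ge1}\re^{-\Lambda k}.
\]
Thus $q$ has radius at least $c\Lambda$, and this tends to infinity.

Since $q=(\re^{\hbar\partial_x}-1)\log\psi$, we have $P=\sum_nB_n(\hbar\partial_x)^nq/n!$, and so
\[
\int P\,\rd x=\int q\,\rd x+\Big[\sum_{n\ge1}\frac{B_n}{n!}\,\hbar^n\partial_x^{n-1}q\Big]_{\text{ends}} .
\]
The integral on the right has radius at least $c\Lambda$. For a closed loop, the end terms cancel beyond order $\hbar$. For an arc, Cauchy's inequality shows that they have radius at least $R_1=\min(c\Lambda,L/2)$. The same bound holds for $P$ on the discs of radius $L/2$ around the ends. On these discs we can therefore write $\psi=\chi\,\re^{S/\hbar}$, with $S'=P_0$ and $\rad\chi\ge R_1$.

\paragraph{Changing charts.}
It remains to match two charts in the middle of a cylinder. A shear $p\to p+kx$ multiplies $\psi$ by a Gaussian and leaves $\chi$ unchanged. After such shears, the momentum in both charts is the linear form defined by the common edge, up to sign and translation. This momentum tends to a constant on the cylinder, so $S''\to0$ on our disc.

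Up to signs and translations, the charts now differ by $x\to x+\kappa p$, for a fixed integer $\kappa$. If $\kappa=0$ there is nothing to match. Otherwise, by (F2), the solutions are related by convolution with a Gaussian of variance $\pm\kappa\hbar$. Since $S''\to0$, the phase has a Morse coordinate $s$, close to the identity, on a disc of radius $L/4$. At the center, the new amplitude is a constant times
\[
\sum_{n\ge0}\frac{(\pm\kappa\hbar/2)^n}{n!}\,\partial_s^{2n}\Big(\chi\,\frac{\rd x}{\rd s}\Big)\Big|_{s=0}.
\]
By Cauchy's inequality and $(2n)!\le4^nn!^2$, this series has radius at least $\min(R_1,L^2/32|\kappa|)$. Its leading term is nonzero, so its logarithm satisfies the same bound.

Beyond order $\hbar$, each quantum period is a finite sum of arc or loop integrals and of $\hbar$ times logarithms of ratios of amplitudes. Since $\Lambda\to\infty$ and $L$ is arbitrary, (\ref{lr}) follows.

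\begin{thebibliography}{99}
\small
\bibitem{voros} A.~Voros, \emph{The return of the quartic oscillator. The complex WKB method}, Ann. Inst. H. Poincar\'e A 39 (1983) 211.
\bibitem{ddp} E.~Delabaere, H.~Dillinger and F.~Pham, \emph{R\'esurgence de Voros et p\'eriodes des courbes hyperelliptiques}, Ann. Inst. Fourier 43 (1993) 163.
\bibitem{dp} E.~Delabaere and F.~Pham, \emph{Resurgent methods in semi-classical asymptotics}, Ann. Inst. H. Poincar\'e A 71 (1999) 1.
\bibitem{in} K.~Iwaki and T.~Nakanishi, \emph{Exact WKB analysis and cluster algebras}, arXiv:1401.7094.
\bibitem{nikolaev} N.~Nikolaev, \emph{Geometry and resurgence of WKB solutions of Schr\"odinger equations}, arXiv:2410.17224.
\bibitem{acdkv} M.~Aganagic, M.~Cheng, R.~Dijkgraaf, D.~Krefl and C.~Vafa, \emph{Quantum geometry of refined topological strings}, arXiv:1105.0630.
\bibitem{gm} J.~Gu and M.~Mari\~no, \emph{On the resurgent structure of quantum periods}, SciPost Phys. 15 (2023) 035, arXiv:2211.03871.
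\bibitem{amp} S.~Alexandrov, M.~Mari\~no and B.~Pioline, \emph{Resurgence of refined topological strings and dual partition functions}, arXiv:2311.17638.
\bibitem{dk} S.~Douaud and A.-K.~Kashani-Poor, \emph{The non-perturbative topological string: from resurgence to wall-crossing of DT invariants}, arXiv:2604.19731.
\bibitem{dml} F.~Del Monte and P.~Longhi, \emph{Monodromies of second order $q$-difference equations from the WKB approximation}, arXiv:2406.00175.
\bibitem{gu} J.~Gu, \emph{BPS invariants from resurgent topological string}, arXiv:2611.15480.
\bibitem{aht} M.~Alim, L.~Hollands and I.~Tulli, \emph{Quantum curves, resurgence and exact WKB}, arXiv:2203.08249.
\bibitem{ghn} A.~Grassi, Q.~Hao and A.~Neitzke, \emph{Exponential networks, WKB and topological string}, arXiv:2201.11594.
\bibitem{akt} T.~Aoki, T.~Kawai and Y.~Takei, \emph{The Bender--Wu analysis and the Voros theory. II}, Adv. Stud. Pure Math. 54 (2009) 19.
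\bibitem{ks} M.~Kontsevich and Y.~Soibelman, \emph{Stability structures, motivic Donaldson--Thomas invariants and cluster transformations}, arXiv:0811.2435.
\bibitem{ks2} M.~Kontsevich and Y.~Soibelman, \emph{Wall-crossing structures in Donaldson--Thomas invariants, integrable systems and mirror symmetry}, arXiv:1303.3253.
\bibitem{ks3} M.~Kontsevich and Y.~Soibelman, \emph{Analyticity and resurgence in wall-crossing formulas}, arXiv:2005.10651.
\bibitem{gmn} D.~Gaiotto, G.~Moore and A.~Neitzke, \emph{Four-dimensional wall-crossing via three-dimensional field theory}, arXiv:0807.4723.
\bibitem{siu} Y.-T.~Siu, \emph{Techniques of extension of analytic objects}, Marcel Dekker, 1974.
\bibitem{skk} M.~Sato, T.~Kawai and M.~Kashiwara, \emph{Microfunctions and pseudo-differential equations}, in Lecture Notes in Math. 287, Springer, 1973.
\bibitem{akkt} T.~Aoki, T.~Kawai, T.~Koike and Y.~Takei, \emph{On the exact WKB analysis of microdifferential operators of WKB type}, Ann. Inst. Fourier 54 (2004) 1393.
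\bibitem{voros77} A.~Voros, \emph{Asymptotic $\hbar$-expansions of stationary quantum states}, Ann. Inst. H. Poincar\'e A 26 (1977) 343.
\bibitem{loday} M.~Loday-Richaud, \emph{Divergent series, summability and resurgence II}, Lecture Notes in Math. 2154, Springer, 2016.
\bibitem{sauzin} C.~Mitschi and D.~Sauzin, \emph{Divergent series, summability and resurgence I}, Lecture Notes in Math. 2153, Springer, 2016.
\bibitem{takei} Y.~Takei, \emph{Sato's conjecture for the Weber equation and transformation theory for Schr\"odinger equations with a merging pair of turning points}, RIMS K\^oky\^uroku Bessatsu B10 (2008) 205.
\bibitem{gr} H.~Grauert and R.~Remmert, \emph{Plurisubharmonische Funktionen in komplexen R\"aumen}, Math. Z. 65 (1956) 175.
\bibitem{gkz} I.~Gelfand, M.~Kapranov and A.~Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.
\bibitem{mikhalkin} G.~Mikhalkin, \emph{Decomposition into pairs-of-pants for complex algebraic hypersurfaces}, Topology 43 (2004) 1035.
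\end{thebibliography}

\end{document}
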